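\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clry}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deft}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The $p$-Laplacian with measurable conductivity]{An inverse problem for the $p$-Laplacian: bounded measurable conductivities in the plane}
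\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in two dimensions the Dirichlet-to-Neumann map of the weighted $p$-Laplace equation determines the conductivity almost everywhere. This holds for every $1<p<\infty$, every bounded open set, and every measurable conductivity bounded above and below by positive constants. For $p\neq2$ it was known for smooth conductivities. In simply connected $C^{1,\alpha}$ domains, measurements on an arbitrary arc are enough. The equation is never linearized. We use solutions that factor through $p$-harmonic functions without critical points, and we let these oscillate like the functions of Wolff.
\end{abstract}

\maketitle

\section{Introduction}

The inverse problem of Calder\'on \cite{C} asks whether the conductivity of a body can be found from voltages and currents on its surface. This paper treats the version of the question in which Ohm's law is replaced by a power law.

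Let $\Omega\subseteq\mR^n$ be a bounded open set and let $1<p<\infty$. Let $\gamma\in L^\infty_+(\Omega)$, meaning that $\gamma$ is measurable and lies between two positive constants. For every real valued $f\in W^{1,p}(\Omega)$ the equation
\begin{equation}\label{eq}
\mdiv(\gamma\abs{\nabla u}^{p-2}\nabla u)=0
\end{equation}
has exactly one weak solution $u_f\in f+W^{1,p}_0(\Omega)$. The Dirichlet-to-Neumann map (DN map) is given by
\[
\langle\Lambda_\gamma f,g\rangle=\int_\Omega\gamma\abs{\nabla u_f}^{p-2}\nabla u_f\cdot\nabla g\,dx,\qquad f,g\in W^{1,p}(\Omega).
\]
This pairing depends only on the boundary values of $f$ and $g$.

When $p=2$, the DN map determines smooth conductivities if $n\geq3$ \cite{SU} and if $n=2$ \cite{N}. Astala and P\"aiv\"arinta \cite{AP} settled the planar problem for all $\gamma\in L^\infty_+$.

The problem for general $p$ was introduced by Salo and Zhong \cite{SZ}. They proved that $\Lambda_\gamma$ determines $\gamma|_{\partial\Omega}$ when $\gamma$ is continuous and $\partial\Omega$ is $C^1$, and they asked about interior uniqueness and partial data. Our main theorem settles interior uniqueness in the plane, with no regularity assumption on the conductivity or on the domain.

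\begin{thm}\label{thm1}
Let $\Omega\subseteq\mR^2$ be a bounded open set, let $1<p<\infty$, and let $\gamma_1,\gamma_2\in L^\infty_+(\Omega)$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$ almost everywhere in $\Omega$.
\end{thm}

Only real boundary values are used, so the theorem also applies to the complex DN map of \cite{SZ}. The same proof gives a result with local data.

\begin{thm}\label{thm2}
Let $\Omega\subseteq\mR^2$ be a bounded simply connected domain of class $C^{1,\alpha}$, $\alpha>0$, and let $\Gamma\subseteq\partial\Omega$ be nonempty and relatively open. Let $1<p<\infty$ and $\gamma_1,\gamma_2\in L^\infty_+(\Omega)$. If
$\langle\Lambda_{\gamma_1}f,g\rangle=\langle\Lambda_{\gamma_2}f,g\rangle$ whenever the traces of $f$ and $g$ are supported in $\Gamma$, then $\gamma_1=\gamma_2$ almost everywhere in $\Omega$.
\end{thm}

In higher dimensions we obtain the following special case.

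\begin{clry}\label{cor}
Let $n\geq3$ and $\Omega=\Omega'\times\Omega''$, where $\Omega'\subseteq\mR^2$ and $\Omega''\subseteq\mR^{n-2}$ are bounded open sets. If $\gamma_1,\gamma_2\in L^\infty_+(\Omega)$ depend only on the first two variables and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$ almost everywhere.
\end{clry}

We now review what was known for $p\neq2$. Brander \cite{Br} recovered $\nabla\gamma$ on the boundary, and convex hulls of inclusions were recovered in \cite{BKS}, \cite{BHKS}. Guo, Kar and Salo \cite{GKS} proved interior uniqueness in the plane for Lipschitz conductivities satisfying $\gamma_1\geq\gamma_2$. The result closest to Theorem \ref{thm1} is due to C\^arstea and Feizmohammadi \cite{CF}, who proved it for $C^\infty$ conductivities in smooth domains. For $n\geq3$, after partial results in \cite{CF}, \cite{LL}, uniqueness for $C^\infty$ conductivities was recently obtained by Qiu, Xu, Zhao and Zhou \cite{QXZZ}; they report that a preprint of Colbrook states the same result.

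The proofs in \cite{CF}, \cite{LL}, \cite{QXZZ} linearize the equation at a solution with nonvanishing gradient. If $\gamma$ is merely measurable, there need not be any solution whose gradient is bounded above and below, so the linearized equation need not be uniformly elliptic.

For $p=2$ we obtain another proof of the theorem of \cite{AP}, without the $\bar\partial$ equation in the spectral parameter. We know of no earlier proof of Theorem \ref{thm2} even in this case. The local result of \cite{ALP} for bounded conductivities uses both the local DN map and the local Neumann-to-Dirichlet map, while \cite{IUY} requires several derivatives of $\gamma$.

Here is the idea of the proof. As in \cite{AP}, we combine a solution $u$ and its conjugate $v$ into a map $u+iv$. The special solutions of \cite{AP} have the form $e^{ikX}$, where $X$ is a normalized quasiconformal map. We replace the exponential by an arbitrary locally invertible map $G$ made of a $p$-harmonic function and its conjugate. The argument then rests on three facts.
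\begin{enumerate}
\item[1.] The equation for $X$ involves $G$ only through the direction of $\nabla\re G$. By Runge's theorem this direction field can be prescribed freely, up to a small error in $L^1$.
\item[2.] If two conductivities have the same DN map, they admit maps $X$ for the same $G$ that agree near infinity. This is shown by deforming $G$ to a linear map.
\item[3.] Where the direction field rotates rapidly like that of Wolff's $p$-harmonic function \cite{W}, the maps $X$ become conformal in the limit, whatever $\gamma$ is. If the rotation is paused for a small fraction of each period in a set $U$, the expansion of $X$ at infinity reveals $\int_U\gamma^{-1}$.
\end{enumerate}
Several ingredients are borrowed. Wolff's functions were brought into this problem in \cite{SZ}. The Beltrami equation for the gradient of a $p$-harmonic function goes back to \cite{BI}. Limits are identified by Minty's argument \cite{Mi} and by oscillating test functions \cite{MT}. The continuation argument is Browder's \cite{Bro}, and reflection was used for local data in \cite{ALP}.

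We do not prove uniqueness for general rough conductivities when $n\geq3$, nor Theorem \ref{thm2} in multiply connected domains, and we give no reconstruction algorithm. According to the preprint \cite{O}, Theorem \ref{thm1} is false for $n=3$ and $p=2$. Whether it holds for $n\geq3$ and $p\neq2$ is left open.

Section \ref{sec_solutions} constructs the special solutions, and Section \ref{sec_compare} compares them for two conductivities. Section \ref{sec_recover} recovers the conductivity and proves the results stated above. Standard facts on Jacobians and Beltrami equations are collected in Appendix \ref{sec_app}.

\subsection*{Notation}

We identify $\mR^2$ with $\mC$, so that $a\cdot b=\re(a\bar b)$ and $\nabla u=\partial_1u+i\partial_2u$. A map $Y=Y^1+iY^2$ has differential $DY$, complex derivatives $Y_z,Y_{\bar z}$, Jacobian
\[
J_Y=\det DY=(i\nabla Y^1)\cdot\nabla Y^2,
\]
and distributional Jacobian $\Det DY$ (see the appendix). Open discs are denoted by $D(z,r)$, and $D_r=D(0,r)$, $\mD=D_1$.

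Let $\sigma(z)=-\bar z$. A real function $u$ is \emph{even} or \emph{odd} if $u\circ\sigma=u$ or $u\circ\sigma=-u$. A map $Y$ is \emph{symmetric} if $Y\circ\sigma=\sigma\circ Y$, that is, if $Y^1$ is odd and $Y^2$ is even.

We put $p'=p/(p-1)$ and $q=\min(p,p')>1$. We write $Y_k\rightharpoonup Y$ if $(Y_k)$ is bounded in $W^{1,q}_\loc\cap L^\infty_\loc$ and $Y_k\to Y$ almost everywhere. Every bounded sequence has a subsequence converging in this sense, and then $DY_k\to DY$ weakly in $L^q_\loc$. The symbols $\lesssim$ and $\sim$ denote one-sided and two-sided bounds up to constants.

\section{Special solutions}\label{sec_solutions}

A \emph{$\gamma$-pair} is a map $F=u+iv$ with $u\in W^{1,p}_\loc$, $v\in W^{1,p'}_\loc$ and
\[
\nabla v=i\gamma\abs{\nabla u}^{p-2}\nabla u.
\]
Then $u$ solves \eqref{eq}, and $v$ solves \eqref{eq} with $(p,\gamma)$ replaced by $(p',\gamma^{1-p'})$. Hence $u$ and $v$ are continuous and obey the comparison principle \cite[Chapter 3]{HKM}. In a disc, every solution of \eqref{eq} is the real part of a $\gamma$-pair, which is unique up to an imaginary constant.

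A \emph{model} is a symmetric $1$-pair $G=u_0+iv_0\in C^1(D_3)$ such that $G(0)=0$ and $\nabla u_0$ vanishes nowhere. In particular $G$ is a local diffeomorphism. Its \emph{direction field} is $\nu=\nabla u_0/\abs{\nabla u_0}$, and $\nu\circ\sigma=\bar\nu$. Apart from this symmetry, direction fields are almost arbitrary.

\begin{lemma}\label{lem_models}
Let $\theta$ be a bounded measurable odd function on $Q=[-4,4]^2$ and let $\eta>0$. There is a model with $\norm{\nu-e^{i\theta}}_{L^1(D_2)}<\eta$.
\end{lemma}

\begin{proof}
Put $\kappa=\sqrt{p-1}$ and $\mu=(1-\kappa)/(1+\kappa)$. Suppose that $\Psi\in W^{1,2}_\loc(D_3)$ is continuous and symmetric, and that
\begin{equation}\label{psi}
\Psi_{\bar z}=\mu e^{2i\re\Psi}\Psi_z.
\end{equation}
Write $\Psi=\tau+i\kappa s$ and $\nu=e^{i\tau}$, and let $\partial_\parallel,\partial_\perp$ be the derivatives in the directions $\nu$ and $i\nu$. Equation \eqref{psi} says that $\partial_\perp\Psi=i\kappa\partial_\parallel\Psi$, or
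\[
\partial_\parallel\tau=\partial_\perp s,\qquad\partial_\perp\tau=-(p-1)\partial_\parallel s.
\]
The first identity means that $e^s\nu$ is curl free, and the second that $e^{(p-1)s}\nu$ is divergence free. Moreover $s$ is even and $\nu\circ\sigma=\bar\nu$. So there is a model with $\nabla u_0=e^s\nu$. It remains to solve \eqref{psi} with $\re\Psi$ close to $\theta$.

By approximation we may assume that $\theta$ is constant on the open squares of a symmetric grid in $Q$. We use Lemma \ref{lem_beltrami} repeatedly. Let $\chi$ be the principal solution of $\chi_{\bar z}=\mu e^{2i\theta}1_Q\chi_z$. It is symmetric, and $\psi=\chi^{-1}$ is the principal solution of
\[
\psi_{\bar z}=-\mu e^{2i\theta\circ\psi}1_{\chi(Q)}\overline{\psi_z}.
\]

Let $W$ be the image under $\chi$ of the union of the open squares. It has full measure in $\chi(Q)$, and $\theta\circ\psi$ is locally constant in $W$. Shrinking the squares, we exhaust $W$ by compact sets with connected complement. By Runge's theorem there are polynomials $H_k\to\theta\circ\psi$ locally uniformly in $W$. Replacing $H_k$ by $(H_k+\sigma\circ H_k\circ\sigma)/2$, we make them symmetric.

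Let $\psi_k$ be the principal solution of
\[
(\psi_k)_{\bar z}=-\mu e^{2i\re H_k}1_{\chi(Q)}\overline{(\psi_k)_z}.
\]
It is symmetric. The coefficients converge almost everywhere, so $\chi_k=\psi_k^{-1}\to\chi$ uniformly. Thus $\chi_k(D_3)\subseteq\chi(Q)$ for large $k$, and in $D_3$ we have $(\chi_k)_{\bar z}=\mu e^{2i\re H_k\circ\chi_k}(\chi_k)_z$. Hence $\Psi_k=H_k\circ\chi_k$ solves \eqref{psi}. Finally, $\Psi_k\to\theta$ at every point of the open squares, and the lemma follows by dominated convergence.
\end{proof}

Let $\gamma\in L^\infty_+(\mD)$. We look for $\gamma$-pairs of the form $G\circ X$. For a continuous Sobolev map $X$ from $\mD$ into the domain of $G$, put
\[
\alpha=DX^T\nu(X),\qquad\beta=DX^T(i\nu(X)),\qquad w=\abs{\nabla u_0(X)}.
\]
If $G\circ X=u+iv$, the chain rule gives
\begin{equation}\label{chain}
\nabla u=w\alpha,\qquad\nabla v=w^{p-1}\beta.
\end{equation}
So if $G\circ X$ is a $\gamma$-pair, then almost everywhere in $\mD$
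\begin{equation}\label{rel}
\beta=i\gamma\abs{\alpha}^{p-2}\alpha,\qquad J_X=\gamma\abs{\alpha}^p,\qquad\abs{DX}\lesssim J_X^{1/p}+J_X^{1/p'}.
\end{equation}
The implied constant depends only on $p$ and the bounds for $\gamma$.

\begin{deft}
The class $\cN$ consists of the maps $X\in W^{1,q}_\loc(\mC)$ that are holomorphic in $\abs z>1$ and satisfy
\[
X(z)=z+\frac{\ell(X)}z+O(z^{-2})\ \text{ at }\infty,\qquad\abs{X(z)}\leq2\max(1,\abs z),
\]
and $\Det DX\geq0$. A map $X\in\cN$ is \emph{admissible for $(\gamma,G)$} if it is continuous in $\mD$, the map $G\circ X$ is a $\gamma$-pair in $\mD$, and
\begin{equation}\label{area}
\int_\mD\phi(X)J_X\leq\int_\mC\phi\qquad\text{for all Borel functions }\phi\geq0.
\end{equation}
\end{deft}

It suffices to check \eqref{area} for $\phi\in C_c(\mC)$. If $X_k\in\cN$ and $X_k\rightharpoonup X$, then $X\in\cN$ and $\ell(X_k)\to\ell(X)$, by Lemma \ref{lem_det}(a) and Montel's theorem.

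Admissible maps are bounded in $W^{1,q}_\loc(\mC)$, \emph{uniformly in $G$}. Indeed, $\abs{DX}^q\lesssim1+J_X$ by \eqref{rel} and by holomorphy outside $\mD$. Also, for $R\geq2$, the integral $\int_{D_R}J_X\leq\Det DX(D_R)$ is controlled by \eqref{circle} and Cauchy's estimates.

Given a model $G$, set $G_t(\zeta)=G(t\zeta)/t$ for $0<t\leq1$, and let $G_0=DG(0)$. Each $G_t$ is a model, defined in $D_{3/t}$ (in $\mC$ if $t=0$), with direction field $\nu(t\,\cdot\,)$. The family is continuous in $C^1(\overline{D}_{5/2})$. Hence there are $\rho\in(0,1/4)$ and $L\geq1$ such that for all $t\in[0,1]$ and $\zeta\in\overline D_2$
\begin{equation}\label{inv}
\begin{gathered}
\abs{\zeta'-\zeta''}\leq L\abs{G_t(\zeta')-G_t(\zeta'')}\quad\text{for }\zeta',\zeta''\in D(\zeta,2\rho),\\
G_t(D(\zeta,\rho))\supseteq D(G_t(\zeta),\rho/L).
\end{gathered}
\end{equation}

We do not claim that admissible maps are unique. The next lemma is a substitute for their continuous dependence on $t$.

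\begin{lemma}\label{lem_chain}
Let $\gamma\in L^\infty_+(\mD)$ be even, let $G$ be a model, and let $0<r<1$ and $\eta>0$. There are numbers $t_0=0,t_1,\dots,t_m=1$ in $[0,1]$ and symmetric maps $X_j$, admissible for $(\gamma,G_{t_j})$, such that
\begin{equation}\label{dist}
\abs{t_{j+1}-t_j}+\sup_{D_r}\abs{X_{j+1}-X_j}<\eta,\qquad0\leq j<m.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a truncated equation.} For $0<\delta<1$ let
\[
h_\delta(s)=\min\{\max\{s^{p-2},\delta\},1/\delta\}.
\]
For $z\in\mD$ define $H_\delta(z,\,\cdot\,):\mC\to\mC$ by
\[
H_\delta\Big(z,\frac{1+\kappa}2\,\omega\Big)=\frac{1-\kappa}2\,\omega,\qquad\kappa=\gamma(z)h_\delta(\abs\omega),\quad\omega\in\mC.
\]
The derivative of $s\mapsto\gamma(z)sh_\delta(s)$ lies between two positive constants. Thus $H_\delta(z,\,\cdot\,)$ is well defined and Lipschitz, with a constant less than one that is independent of $z$. It commutes with rotations and with conjugation.

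Let $\cC$ be the closed convex set of symmetric continuous maps $\overline\mD\to\overline D_2$, with the uniform norm. For $(t,Y)\in[0,1]\times\cC$ let $X$ be the principal solution of
\[
X_{\bar z}=1_\mD\,\nu(tY)^2H_\delta(z,\overline{X_z}),
\]
and put $T_\delta(t,Y)=X|_{\overline\mD}$. By Lemma \ref{lem_beltrami}, $X$ is a symmetric quasiconformal map in $\cN$, and $T_\delta:[0,1]\times\cC\to\cC$ is continuous with precompact range. So the set
\[
K_\delta=\{(t,Y):T_\delta(t,Y)=Y\}
\]
is compact. We identify its points with the corresponding pairs $(t,X)$.

Let $(t,X)\in K_\delta$, and form $\alpha,\beta$ with the model $G_t$. Writing $\nu$ for $\nu(tX)$, we have $\alpha=\bar\nu X_{\bar z}+\nu\overline{X_z}$ and $i\beta=\bar\nu X_{\bar z}-\nu\overline{X_z}$. The equation therefore reads
\begin{equation}\label{trunc}
\beta=i\gamma h_\delta(\abs\alpha)\alpha\quad\text{in }\mD.
\end{equation}
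Since $sh_\delta(s)$ lies between $s$ and $s^{p-1}$, it follows that $\abs{DX}^q\lesssim1+J_X$ uniformly in $\delta$. Also $\int_{D_R}J_X\leq4\pi R^2$ for $R\geq1$. Hence these maps are bounded in $W^{1,q}_\loc(\mC)$ uniformly in $\delta$.

\emph{Step 2: chains in $K_\delta$.} Let $K'$ be the set of points of $K_\delta$ that can be reached from $K_\delta\cap\{t=0\}$ by finitely many steps in $K_\delta$ of length less than $\eta/3$. We claim that $K'$ meets $\{t=1\}$.

The sets $K'$ and $K''=K_\delta\setminus K'$ are at positive distance. So there is a continuous function $g$ on $[0,1]\times\cC$ equal to $1$ on $K'$ and to $-1$ on $K''$. By Schauder's theorem, the map
\[
(t,Y)\mapsto\big(\min\{1,\max\{0,t+g(t,Y)\}\},\ T_\delta(t,Y)\big)
\]
has a fixed point, which belongs to $K_\delta$. If it were in $K''$ we would have $t=0$, contradicting the definition of $K'$. So it is in $K'$, and then $t=1$.

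\emph{Step 3: the limit $\delta\to0$.} Let $\delta_k\to0$ and $(t_k,X_k)\in K_{\delta_k}$. After passing to a subsequence, $t_k\to t$ and $X_k\rightharpoonup X$, where $X\in\cN$ is symmetric. We show that $X$ is admissible for $(\gamma,G_t)$ and that $X_k\to X$ locally uniformly in $\mD$.

Put $F_k=G_{t_k}\circ X_k=u_k+iv_k$. Then $F_k\rightharpoonup F=G_t\circ X=u+iv$ in $\mD$. By \eqref{chain} and \eqref{trunc},
\[
-i\nabla v_k=A_k(z,\nabla u_k),\qquad A_k(z,\xi)=\gamma w_k^{p-2}h_{\delta_k}(\abs\xi/w_k)\xi,
\]
where $w_k(z)\sim1$ uniformly in $k$. The map $A_k(z,\,\cdot\,)$ is monotone. For fixed $\xi\neq0$ and large $k$ it takes the value $\gamma\abs\xi^{p-2}\xi$ at $\xi$, for all $z$. Thus
\[
(\nabla u_k-\xi)\cdot(-i\nabla v_k-\gamma\abs\xi^{p-2}\xi)\geq0.
\]
The only nonlinear term here is $J_{F_k}=\Det DF_k\geq0$. By Lemma \ref{lem_det}(a),(b), the same inequality holds almost everywhere for $u$ and $v$, and $J_F\in L^1_\loc$. Letting $\xi$ run through a countable dense set, Lemma \ref{lem_minty} gives $-i\nabla v=\gamma\abs{\nabla u}^{p-2}\nabla u$. Since $J_F=\gamma\abs{\nabla u}^p$ is locally integrable, $F$ is a $\gamma$-pair, and so it is continuous.

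The maps $F_k$ are open, so $F_k\to F$ locally uniformly by Lemma \ref{lem_det}(d). If $F_k$ has oscillation less than $\rho/L$ on a disc, then \eqref{inv} and the connectedness of the disc show that the oscillation of $X_k$ there is at most $L$ times that of $F_k$. Hence $(X_k)$ is equicontinuous, and $X_k\to X$ locally uniformly in $\mD$.

Each $X_k$ satisfies \eqref{area}, being quasiconformal. The measures $J_{X_k}\,dx$ converge weakly to $\Det DX\geq J_X\,dx$. Testing against $\psi\,\phi(X_k)$, with $\phi\in C_c(\mC)$ nonnegative and a cutoff $\psi\in C_c(\mD)$, we obtain \eqref{area} for $X$.

It follows that for small $\delta$ every point of $K_\delta$ is within $\eta/3$, in the distance used in \eqref{dist}, of a pair $(t,X)$ with $X$ symmetric and admissible for $(\gamma,G_t)$. Points with $t=0$ or $t=1$ can be approximated without changing $t$. Applying this to the chain from Step 2 proves the lemma.
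\end{proof}

\section{Comparison of two conductivities}\label{sec_compare}

Fix $0<r_0<1$ and let $\cR=\{r_0<\abs z<1\}$. Both theorems will be reduced to the following situation.

\medskip
\noindent\textbf{(H)} \emph{The conductivities $\gamma_1,\gamma_2\in L^\infty_+(\mD)$ are even and agree in $\cR$. Every odd solution in $W^{1,p}_\loc(\mD)$ of \eqref{eq} for $\gamma_1$ coincides in $\cR$ with a solution in $W^{1,p}_\loc(\mD)$ for $\gamma_2$.}
\medskip

Under (H), every symmetric $\gamma_1$-pair $F$ in $\mD$ coincides in $\cR$ with a $\gamma_2$-pair $\cT F$, because $\cR$ is connected. The comparison principle, applied to each component, shows that $\cT F$ is unique and that
\begin{equation}\label{contr}
\sup_{D_r}\abs{\cT F-\cT F'}\leq\sqrt2\,\sup_{D_r}\abs{F-F'},\qquad r_0<r<1.
\end{equation}
The key point is that $\cT F$ factors through the same model as $F$.

\begin{lemma}\label{lem_transfer}
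Assume \textup{(H)}. For every model $G$ there are maps $X$ and $\widetilde X$, admissible for $(\gamma_1,G)$ and $(\gamma_2,G)$ respectively, which agree in $\abs z>r_0$. In particular $\ell(X)=\ell(\widetilde X)$.
\end{lemma}

\begin{proof}
Let $X$ be symmetric and admissible for $(\gamma_1,G_t)$. A \emph{lift} of $(t,X)$ is a continuous map $\widetilde X$ from $\mD$ into the domain of $G_t$ such that
\[
G_t\circ\widetilde X=\cT(G_t\circ X)\ \text{ in }\mD,\qquad\widetilde X=X\ \text{ in }\cR.
\]
We extend it by $X$ outside $\mD$.

We first show that a lift is admissible for $(\gamma_2,G_t)$. For $\phi\in C^\infty_c(\mC)$, the map $P(\zeta)=\int_{-\infty}^{\zeta_1}\phi(s,\zeta_2)\,ds+i\zeta_2$ has Jacobian $\phi$. Lemma \ref{lem_det}(c) applies to $P\circ X$ and $P\circ\widetilde X$, and these maps agree in $\cR$. Testing their distributional Jacobians against a cutoff equal to one near $\overline D_{r_0}$, we get
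\[
\int_\mD\phi(\widetilde X)J_{\widetilde X}=\int_\mD\phi(X)J_X.
\]
This proves \eqref{area} for $\widetilde X$. It also shows that $J_{\widetilde X}=0$ almost everywhere on $\{z\in\mD:\abs{\widetilde X(z)}>2\}$, and then $D\widetilde X=0$ there by \eqref{rel}. So $\max(\abs{\widetilde X},2)$ is constant in $\mD$. Since it equals $2$ in $\cR$,
\begin{equation}\label{range}
\widetilde X(\mD)\subseteq\overline D_2.
\end{equation}
Finally, $\Det D\widetilde X$ equals $J_{\widetilde X}\geq0$ in $\mD$ and equals $\Det DX\geq0$ in $\abs z>r_0$. Thus $\widetilde X$ is admissible.

Fix $r\in(r_0,1)$. Suppose that $(t,X)$ has a lift $\widetilde X$. Let $X'$ be symmetric and admissible for $(\gamma_1,G_{t'})$, with $\abs{t-t'}+\sup_{D_r}\abs{X-X'}<\eta$. Put $F=G_t\circ X$ and $F'=G_{t'}\circ X'$. If $\eta<\rho$ is small enough, depending only on $G$, then \eqref{contr} and \eqref{range} give
\[
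\abs{\cT F'-G_{t'}\circ\widetilde X}\leq\abs{\cT F'-\cT F}+\abs{G_t\circ\widetilde X-G_{t'}\circ\widetilde X}<\rho/L\quad\text{in }D_r.
\]
By \eqref{inv}, for each $z\in D_r$ there is a unique $\widetilde X'(z)\in D(\widetilde X(z),\rho)$ with $G_{t'}(\widetilde X'(z))=\cT F'(z)$, and $\widetilde X'$ is continuous. In $D_r\cap\cR$ the point $X'(z)$ has these properties, so $\widetilde X'=X'$ there. Extended by $X'$, the map $\widetilde X'$ is a lift of $(t',X')$.

Now take the chain of Lemma \ref{lem_chain} for $\gamma_1$ and this $\eta$. Its first member has a lift, since $G_0$ is an invertible linear map. By induction so does its last member, for which $t=1$.
\end{proof}

\section{Recovering the conductivity}\label{sec_recover}

We now choose the direction fields. For $0\leq\eps<1$ define an odd continuous function $\vartheta_\eps$ on $\mR$ as follows. On $0\leq y\leq(1-\eps)/2$ it increases from $0$ to $\pi/2$ according to
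\[
y=\frac{2(1-\eps)}{p\pi}\int_0^{\vartheta_\eps(y)}(1+(p-2)\cos^2s)\,ds.
\]
It equals $\pi/2$ on $[(1-\eps)/2,1/2]$, and $\vartheta_\eps(y+1)=\vartheta_\eps(y)+\pi$.

Up to a similarity, $e^{i\vartheta_0(x_1)}$ is the direction of the gradient of Wolff's $p$-harmonic function $e^{-x_2}a(x_1)$. The only property we need is the following averaging identity. For $\eps=0$ it says that the mean matrix is conformal for all $c$ and $\xi$.

\begin{lemma}\label{lem_cell}
Let $0\leq\eps<1$, $c>0$ and $\xi\in\mC\setminus\{0\}$. There is a continuous $1$-periodic function $m:\mR\to\mC$ with mean value
\[
-i\big(1-\eps+\eps c^{-1}\abs\xi^{p-2}\big)\xi
\]
and with the following property. If $N(y)$ is the real matrix with columns $m(y)$ and $\xi$, and $P=N(y)e^{i\vartheta_\eps(y)}$, then
\begin{equation}\label{cell}
N(y)(ie^{i\vartheta_\eps(y)})=ic^{-1}\abs P^{p-2}P.
\end{equation}
Moreover $\abs P\sim1$, uniformly in $y$ and for $c$ in compact subsets of $(0,\infty)$.
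\end{lemma}

\begin{proof}
Write $\vartheta=\vartheta_\eps(y)$ and $\kappa=c^{-1}\abs P^{p-2}$. The conditions on $N$ amount to
\[
\xi=P(\sin\vartheta+i\kappa\cos\vartheta),\qquad m=P(\cos\vartheta-i\kappa\sin\vartheta).
\]
The equation $\abs\xi^2=\abs P^2\sin^2\vartheta+c^{-2}\abs P^{2p-2}\cos^2\vartheta$ determines $\abs P\sim1$ as a smooth, even, $\pi$-periodic function of $\vartheta$. This in turn determines $\kappa$, $P$ and
\[
m=\xi\,\frac{(1-\kappa^2)\sin\vartheta\cos\vartheta-i\kappa}{R^2},\qquad R^2=\sin^2\vartheta+\kappa^2\cos^2\vartheta.
\]
The first term in the numerator is odd in $y$ and contributes nothing to the mean. Where $\vartheta=\pm\pi/2$ we have $\kappa/R^2=c^{-1}\abs\xi^{p-2}$. It remains to show that
\begin{equation}\label{wolff}
\int_0^{\pi/2}\frac\kappa{R^2}(1+(p-2)\cos^2\vartheta)\,d\vartheta=\frac{p\pi}4.
\end{equation}

For $0<\vartheta<\pi/2$ define $\phi\in(0,\pi/2)$ by $\sin\phi=R^{-1}\sin\vartheta$ and $\cos\phi=R^{-1}\kappa\cos\vartheta$. Since $\abs P=\abs\xi/R$,
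\[
\tan\phi\,\sin^{p-2}\phi=c\abs\xi^{2-p}\tan\vartheta\,\sin^{p-2}\vartheta.
\]
Thus $\phi$ increases from $0$ to $\pi/2$, and logarithmic differentiation gives
\[
\frac{1+(p-2)\cos^2\phi}{\sin\phi\cos\phi}\,d\phi=\frac{1+(p-2)\cos^2\vartheta}{\sin\vartheta\cos\vartheta}\,d\vartheta.
\]
We also have $\kappa/R^2=\sin\phi\cos\phi/(\sin\vartheta\cos\vartheta)$. So the integral in \eqref{wolff} equals $\int_0^{\pi/2}(1+(p-2)\cos^2\phi)\,d\phi=p\pi/4$.
\end{proof}

Let $U$ be the union of an open disc in $\mD\cap\{\re z>0\}$ and its image under $\sigma$. Fix $0<\eps<1$ and define the odd functions
\[
\theta_k(\zeta)=\begin{cases}\vartheta_\eps(k\zeta_1),&\zeta\in U,\\ \vartheta_0(k\zeta_1),&\zeta\notin U.\end{cases}
\]
By Lemma \ref{lem_models} there are models $G^{(k)}$ whose direction fields satisfy
\begin{equation}\label{close}
\norm{\nu_k-e^{i\theta_k}}_{L^1(D_2)}\leq1/k.
\end{equation}
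These models do not depend on the conductivity. For $\gamma\in L^\infty_+(\mD)$ put
\[
B_\eps(z,\omega)=\frac\omega{1-\eps+\eps\gamma(z)^{-1}\abs\omega^{2-p}},\qquad B_\eps(z,0)=0.
\]
This function is continuous in $\omega$, and $B_0(z,\omega)=\omega$.

\begin{lemma}\label{lem_limit}
Let $X_k$ be admissible for $(\gamma,G^{(k)})$, and let $X_k\rightharpoonup X$ along a subsequence. Then almost everywhere in $\mD$
\begin{equation}\label{limit}
i\nabla X^1=\begin{cases}B_\eps(z,\nabla X^2)&\text{if }X(z)\in U,\\ \nabla X^2&\text{if }X(z)\notin U.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $(V,\eps_0)$ be either $(U,\eps)$ or $(\mC\setminus\overline U,0)$. Fix $\xi\neq0$, and fix $c$ in a compact interval $I_0\subseteq(0,\infty)$ containing the values of $\gamma$. The constants below may depend on $\xi$ and $I_0$, but not on $c$ or $k$. Apply Lemma \ref{lem_cell} with the parameter $\eps_0$ and put
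\[
\Theta_k(\zeta)=\xi\zeta_2+\int_0^{\zeta_1}m(ks)\,ds,\qquad Y_k=\Theta_k\circ X_k.
\]
The maps $\Theta_k$ are $C^1$, with $D\Theta_k(\zeta)=N(k\zeta_1)$ uniformly bounded. They converge uniformly to the linear map $M$ with columns $-ib\xi$ and $\xi$, where $b=1-\eps_0+\eps_0c^{-1}\abs\xi^{p-2}$. Hence $Y_k\rightharpoonup MX$.

We claim that almost everywhere in $\mD$
\begin{equation}\label{pointwise}
\det(I-DY_k)\geq-C\Big(\abs{\gamma-c}+1_{\{X_k\notin V\}}+\abs{\nu_k-e^{i\theta_k}}(X_k)\,J_{X_k}\Big).
\end{equation}
Fix a point $z$ where \eqref{rel} holds for $X_k$. Put $y=kX_k^1(z)$, $N=N(y)$, $\nu=\nu_k(X_k(z))$, $\nu'=e^{i\vartheta_{\eps_0}(y)}$ and $P=N\nu'$. By \eqref{rel} and \eqref{cell},
\[
\det(I-DY_k)=1-\tr(N\,DX_k)+c^{-1}\gamma\abs P^p\abs\alpha^p.
\]
Since $\abs P\sim1$ and $\abs{DX_k}\lesssim\abs\alpha+\abs\alpha^{p-1}$, this is nonnegative when $\abs\alpha$ is small and when $\abs\alpha$ is large. So we may assume that $\abs\alpha\sim1$, and then $J_{X_k}\sim1$.

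Define a matrix $N'$ by $N'\nu=P$ and $N'(i\nu)=i\gamma(z)^{-1}\abs P^{p-2}P$. Then $\abs{N-N'}\lesssim\abs{\gamma-c}+\abs{\nu-\nu'}$. With $\omega=P/\abs P^2$, we have
\begin{align*}
\det(I-N'DX_k)&=1-P\cdot\alpha-\abs P^{p-2}\abs\alpha^{p-2}P\cdot\alpha+\abs P^p\abs\alpha^p\\
&=\abs P^p(\omega-\alpha)\cdot(\abs\omega^{p-2}\omega-\abs\alpha^{p-2}\alpha)\geq0.
\end{align*}
If $X_k(z)\in V$, then $\nu'=e^{i\theta_k(X_k(z))}$. This proves \eqref{pointwise}.

The last term in \eqref{pointwise} tends to zero in $L^1(\mD)$, by \eqref{area} and \eqref{close}. Since $V$ is open, $\limsup1_{\{X_k\notin V\}}\leq1_{\{X\notin V\}}$ almost everywhere. By Lemma \ref{lem_det}(c), the left side of \eqref{pointwise} equals $1-\mdiv Y_k+\Det DY_k$. Lemma \ref{lem_det}(a) therefore gives
\[
1-\tr(M\,DX)+(\det M)\Det DX\geq-C\big(\abs{\gamma-c}+1_{\{X\notin V\}}\big)
\]
as measures in $\mD$. By Lemma \ref{lem_det}(b), almost everywhere on $\{X\in V\}$ we have
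\[
\det(I-M\,DX)\geq-C\abs{\gamma-c}.
\]

Let $\xi$ and $c$ run through countable dense sets, and let $c\to\gamma(z)$. At almost every $z\in\mD$ with $X(z)\in V$ we obtain, now with $\omega=\xi/\abs\xi^2$,
\[
0\leq\det(I-M\,DX)=b\abs\xi^2\big(B_{\eps_0}(z,\omega)-i\nabla X^1\big)\cdot(\omega-\nabla X^2)
\]
for a dense set of $\omega$. Lemma \ref{lem_minty} gives \eqref{limit} wherever $X(z)\notin\partial U$.

Finally, let $\phi\in C_c(\mC)$ satisfy $0\leq\phi\leq1$ and $\phi=1$ on $\partial U$. By \eqref{rel}, \eqref{area}, H\"older's inequality and weak lower semicontinuity,
\[
\int_\mD\phi(X)\abs{DX}\leq\liminf\int_\mD\phi(X_k)\abs{DX_k}\lesssim\norm\phi_{L^1}^{1/p}+\norm\phi_{L^1}^{1/p'}.
\]
The right side can be made arbitrarily small. So $DX=0$ almost everywhere on $\{z\in\mD:X(z)\in\partial U\}$, and \eqref{limit} holds there too.
\end{proof}

For small $\eps$, equation \eqref{limit} is a perturbation of the Cauchy--Riemann equations. Its first order term contains the conductivity.

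\begin{lemma}\label{lem_expand}
If $X=X_\eps\in\cN$ satisfies \eqref{limit}, then as $\eps\to0$
\[
\ell(X_\eps)=\frac\eps{2\pi}\int_U(1-\gamma^{-1})+o(\eps).
\]
\end{lemma}

\begin{proof}
Put $a=i\nabla X^1$, $b=\nabla X^2$ and $W=\mD\cap X^{-1}(U)$. Then $a=b$ almost everywhere outside $W$, and
\[
X_{\bar z}=\tfrac i2(b-a),\qquad\Delta:=\det(DX-I)=(a-i)\cdot(b-i).
\]
By Lemma \ref{lem_det}(b) and \eqref{circle},
\[
\int_{D_R}\Delta\leq\Det D(X-\mathrm{id})(D_R)\to0\quad\text{as }R\to\infty.
\]
Since $\Delta\geq0$ outside $\mD$, we conclude that $\int_\mD\Delta\leq0$.

Let $E=\{z\in\mD:\abs b\notin[1/2,2]\}$. In $W\setminus E$ we have
\begin{equation}\label{taylor}
a=b+\eps b(1-\gamma^{-1}\abs b^{2-p})+O(\eps^2).
\end{equation}
Hence $\Delta\geq\frac12\abs{b-i}^2-C\eps^2$ in $\mD\setminus E$.

To treat $E$, note that $a$ is a positive multiple of $b$, so $\Delta\geq(\abs a-1)(\abs b-1)$. At each point $\abs a$ is an increasing function of $\abs b$. For small $\eps$ it follows from \eqref{taylor} that $\abs a\geq3/2$ if $\abs b\geq2$, and that $\abs a\leq3/4$ if $\abs b\leq1/2$. Thus $\Delta\gtrsim1+\abs a+\abs b$ in $E$. Altogether,
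\begin{equation}\label{energy}
\int_{\mD\setminus E}\abs{b-i}^2+\int_E(1+\abs a+\abs b)\lesssim\eps^2.
\end{equation}

By \eqref{taylor} and \eqref{energy}, $\norm{X_{\bar z}}_{L^1}\lesssim\eps$ and
\[
\int_\mC X_{\bar z}=-\frac{i\eps}2\int_{W\setminus E}b(1-\gamma^{-1}\abs b^{2-p})+O(\eps^2)=\frac\eps2\int_W(1-\gamma^{-1})+O(\eps^2).
\]
The map $X-\mathrm{id}$ is the Cauchy transform of $X_{\bar z}$. Therefore $\ell(X)=\pi^{-1}\int X_{\bar z}$ and $\norm{X-\mathrm{id}}_{L^1(\mD)}\lesssim\eps$. Since $\partial U$ is a null set, the last bound gives $1_W\to1_U$ in $L^1(\mD)$, and the lemma follows.
\end{proof}

The theorems will follow from the next result.

\begin{prop}\label{prop}
Let $\Omega$ be an open subset of $D_{1/2}\cap\{\re z>0\}$ and let $\gamma_1,\gamma_2\in L^\infty_+(\Omega)$. Suppose that $\langle\Lambda_{\gamma_1}f,g\rangle=\langle\Lambda_{\gamma_2}f,g\rangle$ whenever $f$ and $g$ are restrictions to $\Omega$ of odd functions in $W^{1,p}_\loc(\mD)$. Then $\gamma_1=\gamma_2$ almost everywhere.
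\end{prop}

\begin{proof}
Extend $\gamma_1,\gamma_2$ evenly to $\sigma(\Omega)$, and by $1$ to the rest of $\mD$. We first check (H) with $r_0=1/2$.

Let $u_1$ be an odd solution in $\mD$ for $\gamma_1$. Choose $h\in W^{1,p}_0(\Omega)$ so that $u_1+h$ is a solution in $\Omega$ for $\gamma_2$. Extend $h$ by zero and put $u_2=u_1+h-h\circ\sigma$. Then $u_2$ is odd and equals $u_1$ in $\cR$. For $\phi\in C_c^\infty(\mD)$ let
\[
S_j(\phi)=\int_\mD\gamma_j\abs{\nabla u_j}^{p-2}\nabla u_j\cdot\nabla\phi.
\]
If $\phi$ is even, then $S_2(\phi)=0$ by symmetry. If $\phi$ is odd, then
\[
S_2(\phi)=S_2(\phi)-S_1(\phi)=2\langle\Lambda_{\gamma_2}u_1,\phi\rangle-2\langle\Lambda_{\gamma_1}u_1,\phi\rangle=0.
\]
So $u_2$ is a solution for $\gamma_2$, and (H) holds.

Fix $U$ and $\eps$, and take the models $G^{(k)}$. Lemma \ref{lem_transfer} gives maps $X_k$ and $\widetilde X_k$, admissible for $(\gamma_1,G^{(k)})$ and $(\gamma_2,G^{(k)})$, with $\ell(X_k)=\ell(\widetilde X_k)$. Both sequences are bounded in $W^{1,q}_\loc\cap L^\infty_\loc$. Along a subsequence they converge to maps $X_\eps,\widetilde X_\eps\in\cN$ with $\ell(X_\eps)=\ell(\widetilde X_\eps)$. By Lemma \ref{lem_limit}, these maps satisfy \eqref{limit} for $\gamma_1$ and $\gamma_2$ respectively. Dividing by $\eps$ and using Lemma \ref{lem_expand}, we find
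\[
\int_U\gamma_1^{-1}=\int_U\gamma_2^{-1}.
\]
Since the conductivities are even, this equality holds with $U$ replaced by any disc in $\mD\cap\{\re z>0\}$. The Lebesgue differentiation theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Move $\Omega$ into $D_{1/2}\cap\{\re z>0\}$ by a translation and a dilation, and apply Proposition \ref{prop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose a smooth convex domain $\Omega_0\subseteq D_{1/2}\cap\{\re z>0\}$ whose boundary contains an open segment $S$ of the imaginary axis. Choose a conformal map $\Phi:\Omega_0\to\Omega$ whose extension to the boundary takes the closed arc $\partial\Omega_0\setminus S$ into $\Gamma$. By the Kellogg--Warschawski theorem \cite[Theorem 3.5]{P}, $\abs{\Phi'}$ lies between two positive constants. So the functions
\[
\gamma_j^0=(\gamma_j\circ\Phi)\abs{\Phi'}^{2-p}
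\]
belong to $L^\infty_+(\Omega_0)$. A change of variables gives
\[
\langle\Lambda_{\gamma_j^0}(f\circ\Phi),g\circ\Phi\rangle=\langle\Lambda_{\gamma_j}f,g\rangle.
\]
Odd functions have zero trace on $S$, so they correspond to functions on $\Omega$ whose traces are supported in $\Gamma$. Proposition \ref{prop} gives $\gamma_1^0=\gamma_2^0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $f\in W^{1,p}(\Omega')$ let $E_j(f)$ be the minimum of $\int_{\Omega'}\gamma_j\abs{\nabla u}^p$ over $u\in f+W^{1,p}_0(\Omega')$. The minimizer $u$ for $\gamma_1$, regarded as a function on $\Omega$, is a solution there. Let $\tilde u\in u+W^{1,p}_0(\Omega)$ be the solution for $\gamma_2$. Almost every slice of $\tilde u$ lies in $f+W^{1,p}_0(\Omega')$, so
\[
\abs{\Omega''}E_1(f)=\langle\Lambda_{\gamma_1}u,u\rangle=\langle\Lambda_{\gamma_2}u,u\rangle=\int_\Omega\gamma_2\abs{\nabla\tilde u}^p\geq\abs{\Omega''}E_2(f).
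\]
Exchanging the conductivities, we get $E_1=E_2$. The planar DN maps are the G\^ateaux derivatives of $E_j/p$. They therefore agree, and Theorem \ref{thm1} applies.
\end{proof}

\appendix

\section{Jacobians and Beltrami equations}\label{sec_app}

For $Y\in W^{1,q}_\loc\cap L^\infty_\loc$, the distributional Jacobian is defined by
\[
\langle\Det DY,\phi\rangle=-\int Y^1\,d\phi\wedge dY^2.
\]
It is bilinear and antisymmetric in $(Y^1,Y^2)$, and it equals $J_Y$ if $Y\in W^{1,2}_\loc$. If $\Det DY$ is a measure, radial test functions give
\begin{equation}\label{circle}
\Det DY(D(z_0,r))=\int_{\partial D(z_0,r)}Y^1\,dY^2\quad\text{for almost every }r.
\end{equation}
Part (b) of the next lemma is a version of a theorem of M\"uller \cite{Mu}.

\begin{lemma}\label{lem_det}
\begin{enumerate}
\item[(a)] If $Y_k\rightharpoonup Y$, then $\Det DY_k\to\Det DY$ as distributions.
\item[(b)] If $\Det DY\geq0$, then it is a Radon measure whose absolutely continuous part has density $J_Y$.
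\item[(c)] If $Y$ is locally of the form $h\circ F$, where $F$ is a $\gamma$-pair and $h$ is $C^1$, then $Y\in W^{1,q}_\loc$ and $\Det DY=J_Y\in L^1_\loc$.
\item[(d)] If $F_k\rightharpoonup F$, the maps $F_k$ are continuous and open, and $F$ is continuous, then $F_k\to F$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $Y_k^1\to Y^1$ strongly in $L^{q'}_\loc$ and $DY_k\to DY$ weakly in $L^q_\loc$.

(b) Let $z_0$ be an $L^q$ Lebesgue point of $DY$ at which the measure has a density. For suitable constants $c_s$, the maps $(Y(z_0+sz)-c_s)/s$ converge to $DY(z_0)z$ in $W^{1,q}(\mD)$ as $s\to0$. Along a sequence they converge in $W^{1,q}(\partial D_r)$, hence uniformly on $\partial D_r$, for almost every $r<1$. By \eqref{circle}, $s^{-2}\Det DY(D(z_0,sr))\to\pi r^2J_Y(z_0)$ along this sequence.

(c) The mollifications $F_s$ converge to $F$ locally uniformly and in $W^{1,q}_\loc$. Their components converge in $W^{1,p}_\loc$ and $W^{1,p'}_\loc$ respectively, so $J_{F_s}\to J_F$ in $L^1_\loc$. Now pass to the limit in $\Det D(h\circ F_s)=J_h(F_s)J_{F_s}$.

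(d) Fix a disc $D(z_0,2r)$, compactly contained in the domain, on which $F$ has small oscillation, and take any subsequence. By Fubini's theorem and Fatou's lemma, there are a radius $r'\in(r,2r)$ and a further subsequence that is bounded in $W^{1,q}(\partial D(z_0,r'))$ and converges to $F$ almost everywhere on that circle. It then converges uniformly on the circle. The components of an open map obey the maximum principle, so $\abs{F_k-F}$ is eventually small in $D(z_0,r)$.
\end{proof}

\begin{lemma}[Minty \cite{Mi}]\label{lem_minty}
Let $A:\mC\to\mC$ be continuous. If $(a-A(\omega))\cdot(b-\omega)\geq0$ for a dense set of $\omega$, then $a=A(b)$.
\end{lemma}

\begin{proof}
The inequality holds for all $\omega$ by continuity. Take $\omega=b+s\zeta$ with $\zeta$ arbitrary, divide by $s>0$, and let $s\to0$.
\end{proof}

A \emph{principal solution} of a Beltrami equation is a solution $X\in W^{1,2}_\loc(\mC)$ with $X(z)=z+O(1/z)$ at infinity. The following facts are standard; compare \cite[Chapters 5 and 8]{AIM}.

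\begin{lemma}\label{lem_beltrami}
Let $\lambda<1$ and $R>0$. Let $H(z,\xi)$ be measurable in $z$, $\lambda$-Lipschitz in $\xi$, and zero when $\xi=0$ or $\abs z>R$. Then $X_{\bar z}=H(z,X_z)$ has a unique principal solution. It is a quasiconformal homeomorphism of $\mC$ with $\abs{X(z)}\leq2\max(R,\abs z)$, and a H\"older norm of $X-\mathrm{id}$ is bounded in terms of $\lambda$ and $R$.

If $H(\sigma z,\bar\xi)=\overline{H(z,\xi)}$, then $X$ is symmetric. If $H_k$ satisfy the assumptions with the same $\lambda$ and $R$, and $H_k(z,\,\cdot\,)\to H(z,\,\cdot\,)$ pointwise for almost every $z$, then $X_k\to X$ and $X_k^{-1}\to X^{-1}$ uniformly.
\end{lemma}

\begin{proof}
Write $X-\mathrm{id}$ as the Cauchy transform of $\omega=X_{\bar z}$, and let $\mathcal S$ be the Beurling transform. The equation becomes $\omega=H(z,1+\mathcal S\omega)$. The right side is a contraction on $L^2$, and on $L^s$ for some $s=s(\lambda)>2$. This gives existence, uniqueness and the H\"older bound. It also gives
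\[
\norm{\omega_k-\omega}_{L^s}\lesssim\norm{H_k(\,\cdot\,,X_z)-H(\,\cdot\,,X_z)}_{L^s}\to0,
\]
so $X_k\to X$ uniformly. Symmetry follows from uniqueness.

Since $\abs{X_{\bar z}}\leq\lambda\abs{X_z}$, the map $X$ is the principal solution of a linear Beltrami equation. It is therefore a quasiconformal homeomorphism \cite[Theorem 5.3.2]{AIM}. The bound for $\abs X$ is Koebe's theorem for the univalent function $X$ in $\abs z>R$. The inverses converge because $X^{-1}$ is uniformly continuous.
\end{proof}

\end{document}
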